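\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\pa}{\partial}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\jx}{\langle x\rangle}

\title[Non-Uniqueness for Non-Integrable Equations]{Non-Uniqueness for Non-Integrable KdV-Type and Derivative Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider KdV-type equations with cubic second-order derivative nonlinearities and derivative nonlinear Schr\"odinger equations on the line, each with the quintic term allowed by scaling. The critical space is $L^2$, while contraction arguments stop at $H^{3/4}$ and $H^{1/2}$, respectively. We prove that uniqueness fails below these exponents when the six-wave interactions are inelastic: a dense set of data admits a continuum of classical solutions, each a limit in $C_tH^s$ of Schwartz solutions. Thus $3/4$ cannot be lowered for any nonzero quintic perturbation of the third-order Kaup--Newell flow. Likewise, a derivative Schr\"odinger equation with nonzero self-interaction is well-posed below $H^{1/2}$ if and only if it is completely integrable.
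\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the lowest Sobolev regularity at which one can solve
\begin{equation}\label{eq}
iu_t=D^mu+\cN(u),\qquad \cN=\cN_3+\cN_5,\qquad u(x,0)=u_0(x),\qquad x\in\R,
\end{equation}
where $D=-i\pa_x$ and $m\in\{2,3\}$. Here $\cN_3$ is a real linear combination of monomials $D^{j_1}u\,\overline{D^{j_2}u}\,D^{j_3}u$ with $m-1$ derivatives in total. The term $\cN_5$ is a complex linear combination of monomials with three factors $u$, two factors $\bar u$ and $m-2$ derivatives. For $m=3$ we obtain the KdV-type equations
\begin{equation}\label{kdv}
u_t-u_{xxx}=i\bigl(\mathsf c_1|u|^2u_{xx}+\mathsf c_2u^2\bar u_{xx}+\mathsf c_3\bar uu_x^2+\mathsf c_4u|u_x|^2\bigr)+\mathsf d_1|u|^4u_x+\mathsf d_2|u|^2u^2\bar u_x,
\end{equation}
with $\mathsf c_j\in\R$ and $\mathsf d_j\in\C$. For $m=2$ we obtain the derivative nonlinear Schr\"odinger equations
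\begin{equation}\label{dnls}
iu_t+u_{xx}+i\mathsf a|u|^2u_x+i\mathsf bu^2\bar u_x+\mathsf c|u|^4u=0,\qquad \mathsf a,\mathsf b\in\R,\quad \mathsf c\in\C .
\end{equation}
In both cases the scaling-critical space is $L^2(\R)$.

Contraction arguments reach the exponent $s=m/4$. Chen, Chen and Wang \cite{CCW} proved local well-posedness in $H^s$, $s\ge3/4$, for data of small $L^2$ norm and a class of equations containing \eqref{kdv}. They also proved global well-posedness in this range for the third-order Kaup--Newell flow. For $m=2$ the local theory in $H^{1/2}$ goes back to Takaoka \cite{Ta}. Below these exponents the known negative results say that the solution map is not $C^3$, or not uniformly continuous; see \cite{BL} and the discussion in \cite{CCW}. The same holds for the cubic NLS and modified KdV equations at their respective thresholds \cite{KPV2,CCT}.

Such results leave well-posedness undecided. A priori bounds can persist below the threshold \cite{KT,CHT}, and for integrable equations the method of commuting flows gives continuous dependence far below it \cite{KV,HKV}. In particular, Harrop-Griffiths, Killip, Ntekoume and Vi\c san \cite{HKNV} proved that $iu_t+u_{xx}+i(|u|^2u)_x=0$ is globally well-posed in $H^s$ for all $s\ge0$. This raises the question whether integrability is only a tool in these theorems, or whether they are false without it. We show that for \eqref{eq} well-posedness below $m/4$ is destroyed by the classical six-wave obstruction to integrability.

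To state this obstruction, let $\mathfrak c(\xi_1,\xi_2,\xi_3)$ and $\mathfrak d(\xi_1,\dots,\xi_5)$ be the symbols of $\cN_3$ and $\cN_5$. The variables of even index belong to the conjugated factors, and the symbols are symmetrized within each parity. For example, $|u|^2D^2u$ has the symbol $(\xi_1^2+\xi_3^2)/2$ and $u^2\overline{Du}$ has the symbol $\xi_2$. Put
$$
\mu=\mathfrak c(1,1,1),\qquad \xi_{ijk}=\xi_i-\xi_j+\xi_k,\qquad
\mathfrak b_{ijk}=\frac{2\mathfrak c(\xi_i,\xi_j,\xi_k)}{\xi_i^m-\xi_j^m+\xi_k^m-\xi_{ijk}^m}.
$$
Three unit plane waves force a bound wave of amplitude $\mathfrak b_{ijk}$. Five of them force the output frequency $\xi_1-\xi_2+\xi_3-\xi_4+\xi_5$ with the amplitude
\begin{equation}\label{tree}
\cT=12\mathfrak d+2\sum_{l=1,3,5}\Bigl(\mathfrak c(\xi_{i2k},\xi_4,\xi_l)\mathfrak b_{i2k}+\mathfrak c(\xi_{i4k},\xi_2,\xi_l)\mathfrak b_{i4k}+\mathfrak c(\xi_i,\xi_{2l4},\xi_k)\mathfrak b_{2l4}\Bigr),
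\end{equation}
where $\{i,k,l\}=\{1,3,5\}$. We use the resonances in which one of the six frequencies is zero. For $\xi\in\R^4$ let $\xi_0=\xi_1-\xi_2+\xi_3-\xi_4$, and on the cone
$$
\mathcal C=\{\xi\in\R^4:\ \xi_1^m-\xi_2^m+\xi_3^m-\xi_4^m=\xi_0^m\}
$$
define the rational functions
$$
\cT_{\rm in}=\cT(\xi_1,\xi_2,\xi_3,\xi_4,0),\qquad \cT_{\rm out}=\cT(\xi_2,\xi_1,\xi_4,\xi_3,\xi_0).
$$
If $\cN$ is a total $x$-derivative, then the output frequency is a factor of $\cT$. In that case we remove this factor before defining $\cT_{\rm out}$, and we set $\nu=1$. Otherwise we set $\nu=0$.

\begin{defn}
Equation \eqref{eq} is inelastic if $\mu\ne0$ and neither $\cT_{\rm in}$ nor $\cT_{\rm out}$ vanishes identically on $\mathcal C$.
\end{defn}

We can now state the main theorem.

\begin{thm}\label{main}
Suppose that \eqref{eq} is inelastic, and let $0\le s<m/4$. For a dense set of $u_0\in H^s(\R)$ there exist $T>0$, times $t_k\downarrow0$, and solutions $u^\theta\in C([0,T];H^s)$, $0\le\theta\le1$, with $u^\theta(0)=u_0$, such that:
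\begin{itemize}
\item[(i)] each $u^\theta$ is the limit in $C([0,T];H^s)$ of a sequence of Schwartz solutions;
\item[(ii)] each $u^\theta$ is a classical solution, and $\cN(u^\theta)\in L^\infty([0,T];H^s)$;
\item[(iii)] if $\theta\ne\theta'$, then $u^\theta(t_k)\ne u^{\theta'}(t_k)$ for all large $k$.
\end{itemize}
Consequently, the solution map on Schwartz data has no continuous extension to any nonempty open subset of $H^s$, on any time interval $[0,T']$, even as a map into distributions.
\end{thm}

\begin{rem}
By {\rm(ii)}, the solutions lie in the Bourgain space $X^{s,1}$ on $[0,T]$, so uniqueness cannot be restored by a condition in $X^{s,b}$, $b\le 1$. The data may be arbitrarily small. Hence, for inelastic equations, the exponent $3/4$ in \cite[Theorem 1.1]{CCW} cannot be improved by any method.
\end{rem}

The best known integrable member of \eqref{kdv} is the third-order flow of the Kaup--Newell hierarchy \cite{KN},
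\begin{equation}\label{kn}
u_t=u_{xxx}+3i(|u|^2u_x)_x-\tfrac32(|u|^4u)_x .
\end{equation}

\begin{cor}\label{corkdv}
The conclusions of Theorem \ref{main} hold for all $0\le s<3/4$ for the following equations:
\begin{itemize}
\item[(a)] \eqref{kn} with any nonzero term $\mathsf d_1|u|^4u_x+\mathsf d_2|u|^2u^2\bar u_x$ added, in particular with $3/2$ replaced by any other number;
\item[(b)] $u_t-u_{xxx}=i|u|^2u_{xx}$;
\item[(c)] \eqref{kdv} with any given $\mathsf c_j$ satisfying $\mathsf c_1+\mathsf c_2+\mathsf c_3\ne\mathsf c_4$, for all $(\mathsf d_1,\mathsf d_2)\in\C^2$ outside one complex line and one point.
\end{itemize}
\end{cor}

For \eqref{dnls} we have $\mu=\mathsf a-\mathsf b$, and the condition for complete integrability is $\mathsf c=\frac14\mathsf b(2\mathsf b-\mathsf a)$; see \cite{CC}. Together with \cite{HKNV}, Theorem \ref{main} gives an equivalence.

\begin{thm}\label{thmdnls}
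Let $\mathsf a\ne\mathsf b$ and $0\le s<1/2$. The following are equivalent:
\begin{itemize}
\item[(i)] for some $T>0$, the solution map of \eqref{dnls} extends continuously from Schwartz data to a nonempty open subset of $H^s$, with values in $C([0,T];H^s)$;
\item[(ii)] \eqref{dnls} is globally well-posed in $H^s$, that is, such an extension exists on all of $H^s$ for every time interval;
\item[(iii)] $\mathsf c=\frac14\mathsf b(2\mathsf b-\mathsf a)$.
\end{itemize}
\end{thm}

We do not treat $\mu=0$, non-real cubic symbols, or nonlinearities without phase invariance. For $m=3$ we make no claim about equations that are not inelastic, such as \eqref{kn} itself.

Non-uniqueness for periodic NLS and KdV-type equations was obtained in \cite{Ch,GMPR,Pe} for generalized solutions, whose nonlinearity has to be given a special meaning. Our mechanism is different. Near a large frequency $N$, equation \eqref{eq} is approximated by the focusing cubic NLS, as in \cite{CCT}. A packet of $H^s$ norm about $N^{s-m/4+\delta}$ is modulationally unstable, and in time $N^{-\delta}$ it amplifies a sideband by any prescribed power of $N$. We place such packets at frequencies $N_1\ll N_2\ll\cdots$, far from one another. Once the sideband of the $k$th packet has grown, four weak waves of much higher frequency meet inside this packet. Through $\cT_{\rm in}$ they create a fifth wave, the \emph{messenger}, proportional to the sideband. The messenger meets four other weak waves inside the $(k-1)$th packet, where it creates a sideband through $\cT_{\rm out}$. The loss in this transfer is polynomial, and the next amplification makes up for it. A perturbation can therefore descend from infinite frequency in an arbitrarily short time.

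This is an inverse cascade of errors in the sense of Lorenz \cite{Lo}. A cascade through lacunary frequencies, driven by a different mechanism, was used by Coiculescu and Palasek \cite{CP} for the Navier--Stokes equations. The link between resonant amplitudes and conservation laws is due to Zakharov and Schulman \cite{ZS}. We use resonant geometric optics \cite{JMR,CDS} and high-order approximate solutions in the manner of Grenier \cite{Gr}.

Two difficulties remain. First, the weak waves also modulate each packet they cross, and this effect is far larger than the signal. We show that it does not reach the unstable frequencies. Second, a packet stays unstable after it has been used, so it cannot be followed by an explicit approximation. We let it absorb the low frequencies of the error, an idea related to determining modes \cite{FP}, and we control the rest of the error by a modified energy.

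Section 2 fixes the parameters and collects the basic lemmas. Section 3 constructs the approximate solutions, and Section 4 proves the a priori estimates. The theorems are proved in Section 5.

{\bf Notations.} We write $x\lesssim y$ for $x\le Cy$, and $\jx=(1+x^2)^{1/2}$. We fix an even function $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$. The residual of a function $V$ is $\Res(V)=iV_t-D^mV-\cN(V)$. For $\alpha\in\Z^4$, $|\alpha|$ is the $\ell^1$ norm. The standard basis of $\Z^4$ is $e_1,\dots,e_4$, and $e_0=e_1-e_2+e_3-e_4$.

\section{Preliminaries}

Fix an inelastic equation, an exponent $0\le s<m/4$, and $\varphi\in C_c^\infty(\R)$. We shall construct $u_0$ close to $\varphi$. The sign of $\mu$ is reversed by $x\mapsto-x$ if $m=2$, and by $u\mapsto\bar u$ if $m=3$. These changes preserve inelasticity. After multiplying $u$ by a constant, we may assume that $\mu=-1$.

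\subsection{Parameters and function spaces}
We choose, in this order, a large $A_1$, a small $\delta>0$, a large $A_2$, and a large $N_1$. For $k\ge1$ define
$$
K_k=N_k^{A_1},\qquad R_{k+1}=K_k^3,\qquad N_k=R_k^{A_2}.
$$
We call $k$ the \emph{level}, and omit it when it is clear. Put $\beta=\binom m2$ and
\begin{gather*}
\ell=N^{(m-2)/2},\qquad L=N^\delta\ell,\qquad \eta=N^{-m/2},\qquad t_k=N^{-\delta},\\
\varepsilon=K^{-1},\qquad a=K^{-40},\qquad z=K^{-500},\qquad
\sigma_k=z_{k+1}a_{k+1}^8\varepsilon_{k+1}^{2+\nu}L_{k+1}L_kN_k^\nu,\\
\lambda=t_k^{-1}\log(z/\sigma),\qquad \kappa=\ell^{-1}(\lambda/\beta)^{1/2}.
\end{gather*}
The sideband of level $k$ will have the frequencies $N\pm\kappa$. It will grow at the rate $\lambda$, from size $\sigma$ at time $0$ to size $z$ at time $t_k$. Note that
$$
K_{k+1}^{-823}\le\sigma_k\le K_{k+1}^{-821},\qquad \lambda\sim N^\delta\log N,\qquad N^{\delta/2}\le\kappa\ell\le N^\delta .
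$$

Multiplicative constants may depend on everything chosen before $N_1$, but not on $N_1$ or $k$. A constant $C$ in an \emph{exponent} is also independent of $A_1,\delta,A_2$. Only finitely many such exponents are used, so we may assume that
\begin{equation}\label{order}
N^C\le K^{1/2},\qquad N^{C\delta}\le N^{1/1000},\qquad R^C\le N^{\delta/100}.
\end{equation}
The symbol $o(1)$ refers to $N_1\to\infty$, uniformly in $k$.

We write $f\in\cA(\Lambda)$ if $|\pa^jf|\le C_jN^C\Lambda^j$ for all $j\ge0$, with $C$ independent of $j$. Functions in $\cA(\ell^{-1})$ are called \emph{slow}. Clearly $\cA(\ell^{-1})\subset\cA(R)\subset\cA(N)$. Interpolation with a derivative of high order shows that, when $\varrho$ is a fixed power of $N$,
\begin{equation}\label{interp}
f\in\cA(\Lambda),\quad |f|\le\varrho\quad\Longrightarrow\quad |\pa^jf|\le N^{o(1)}\varrho\Lambda^j\quad\text{for each }j.
\end{equation}
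A function is \emph{negligible} if it and each of its derivatives are $O(N^{-n})$ for every $n$. Errors are measured in the norm
$$
\|r\|_\Sigma^2=\sum_{i=0}^{16}\bigl\|\jx^{(16-i)/4}\pa_x^ir\bigr\|_{L^2}^2 .
$$
The local Sobolev inequality gives
\begin{equation}\label{sob}
|\pa^lr(x)|\lesssim\jx^{(l-15)/4}\|r\|_\Sigma,\qquad l\le15 .
\end{equation}
We call $V$ an \emph{approximate solution} of level $k$ if $\|\Res(V)(t)\|_\Sigma\le\sigma^2$. Since $\sigma$ is a fixed power of $N$, every iteration below can be stopped after a number of steps that is independent of $k$.

Put
$$
X(t)=-N^{40}+mN^{m-1}t,\qquad y=\frac{x-X(t)}\ell,\qquad \psi=N(x-X(t))+(m-1)N^mt .
$$
If $u=N^{(1-m)/2}e^{i\psi}B(y,t)$, we call $B$ the \emph{envelope} of $u$. Equation \eqref{eq} becomes
\begin{equation}\label{nls}
iB_t=\beta D^2B-|B|^2B+\eta\,\mathcal E(B),
\end{equation}
where $D=-i\pa_y$. Here $\mathcal E$ is a phase-invariant differential polynomial with bounded coefficients, of order at most $3$ and degree at most $5$. Its linear part is $(m-2)D^3B$.

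\begin{defn}
A packet of level $k$ is a function whose envelope is supported in $|y|\le2N^{1/10}$ and satisfies $\|B\|_{H^{25}}+\|B_t\|_{H^{20}}\le N^{100\delta}$.
\end{defn}

For $0\le t\le1$, a packet $v$ is supported where $\jx\sim N^{40}$, and
\begin{equation}\label{size}
\|v\|_{H^s}+\|\cN(v)\|_{H^s}\le N^{s-m/4+C\delta}\le N^{-\delta},
\end{equation}
provided that $\delta$ is small in terms of $m/4-s$.

\subsection{Basic estimates}
The following local theory is standard; compare \cite{Ka,KPV1}.

\begin{lem}\label{local}
Schwartz data generate a unique maximal Schwartz solution of \eqref{eq}. It can be continued as long as $\|u(t)\|_\Sigma$ remains bounded.
\end{lem}

\begin{proof}
We recall the estimate behind the energy method. Let $\Sigma^J$ be the analogue of $\Sigma$ with $J\ge16$ derivatives, and let $u_i=\jx^{(J-i)/4}\pa^iu$. If $m=2$, the nonlinear terms that lose a derivative have the form $\mathsf pDu_i+\mathsf q\overline{Du_i}$ with $\mathsf p$ real. They are removed by integration by parts. If $m=3$, the nonlinear terms that lose derivatives have coefficients $O(\jx^{-2})$. They are absorbed by the smoothing term produced by Kato's weight $\exp(-C\int_{-\infty}^x\langle x'\rangle^{-3/2}dx')$, where $C$ depends on a bound for $\|u\|_\Sigma$. In each case an energy equivalent to $\|u\|^2_{\Sigma^J}$ grows at a rate controlled by the norm in $\Sigma^{\max(16,J-1)}$. The same estimate holds in $L^2$ for differences. The usual regularization argument now applies.
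\end{proof}

The next two lemmas propagate low frequencies for a short time, and weak high-frequency waves for a unit time.

\begin{lem}\label{short}
Let $f$ be supported in $|x|\le N$, with $|\pa^jf(x)|\le C_j\varrho(x)R^j$ and $\varrho\le R$. There is an approximate solution $w$ on $|t|\le t_k$, with $w(0)=f$ and $\operatorname{supp}w(t)\subset\operatorname{supp}f$, such that $|\pa^j(w-f)|\le C_j'\varrho\, t_kR^{j+7}$.
\end{lem}

\begin{proof}
Set $w_0=f$ and $w_{n+1}=f-i\int_0^t(D^mw_n+\cN(w_n))\,dt'$. By induction,
$$
|\pa^j(w_{n}-w_{n-1})|\le C_{j,n}\varrho R^j(t_kR^7)^{n}.
$$
Since $t_kR^7\le N^{-\delta/2}$, we can take $w=w_n$ with $n$ large.
\end{proof}

\begin{lem}\label{free}
Let $f=\sum_\xi e^{iK\xi x}f_\xi$, where $\xi$ runs over a fixed finite set. Suppose that the $f_\xi$ are supported in an interval $I\subset[-N^{42},N^{42}]$ and $|\pa^jf_\xi|\le C_jK^{-39}N^j$. Assume that either
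\begin{itemize}
\item[(a)] there is only one $\xi$, and $J$ is a fixed open interval containing $m\xi^{m-1}$; or
\item[(b)] $m=3$, and $J=[0,C]$ with $C$ large.
\end{itemize}
Then there is an approximate solution $\omega$ on $|t|\le1$ with $\omega(0)=f$. It is supported within $O(N)$ of $I+tK^{m-1}J$, and $|\pa^j\omega|\le C_j'K^{j-38}$. In case {\rm(a)}, also $|\pa^j(e^{-iK\xi x}\omega)|\le C_j'K^{-38}N^j$.
\end{lem}

\begin{proof}
Consider the Picard iterates of the Duhamel formula. Each is a finite sum $\sum e^{iK\xi x}g_\xi$ with $\|\pa^jg_\xi\|_{L^2}\lesssim K^{-77/2}N^j$. In case (a) no new $\xi$ appears, by phase invariance. Each step multiplies the residual by $O(K^{-70})$.

Up to negligible errors, $\widehat{g_\xi}$ is supported in $[-K^{1/2},K^{1/2}]$. By non-stationary phase, the kernel of $e^{-itD^m}\chi((D-K\xi)/K^{1/2})$ is $O(K^{1/2}d^{-n})$, for every $n$, at distance $d\ge1$ from $tK^{m-1}J$. In case (b) we use here that all group velocities are nonnegative. Since $J$ is convex, each iterate is negligible outside an $O(N)$-neighborhood of $I+tK^{m-1}J$. We take a high iterate and cut it off smoothly there.
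\end{proof}

\subsection{Resonances}
For $\xi\in\mathcal C$ and $\alpha\in\Z^4$ put $\xi_\alpha=\sum\alpha_j\xi_j$, $\Omega_\alpha=\sum\alpha_j\xi_j^m$ and $c_\alpha=m\xi_\alpha^{m-1}$. We abbreviate $c_j=m\xi_j^{m-1}$ for $0\le j\le4$. We call $\alpha$ \emph{resonant} if $\Omega_\alpha=\xi_\alpha^m$.

\begin{lem}\label{generic}
There is $\xi\in\mathcal C$ with the following properties. The amplitudes $\cT_{\rm in}$ and $\cT_{\rm out}$ are nonzero. The velocities $c_0,\dots,c_4$ are positive and distinct, $c_0$ is the smallest, and $c_4\ge4c_0$. The resonant vectors are $0,e_0,\dots,e_4$, together with their negatives when $m=3$.
\end{lem}

\begin{proof}
The cone contains $\xi^*=(4,2,5,6)$ if $m=2$, and $\xi^*=(7,5,8,9)$ if $m=3$. In both cases $\xi_0^*=1$. The conditions on the velocities hold near $\xi^*$.

Let $G=\xi_1^m-\xi_2^m+\xi_3^m-\xi_4^m-\xi_0^m$. At a complex critical point of $G$ we have $\xi_j=\pm\xi_0$ for all $j$. Then $\xi_0$ is an even multiple of itself, so $\xi=0$. Thus $G$ defines a smooth projective surface, and it is irreducible. A polynomial that vanishes on a nonempty open subset of $\mathcal C$ is therefore divisible by $G$.

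Suppose that $\Omega_\alpha-\xi_\alpha^m=cG$ as polynomials. Compare the coefficients of $\xi_i^{m-1}\xi_j$ for $i\neq j$. If $c=0$, we find $\alpha=ne_j$ with $1\le j\le4$. If $c\ne0$, we find $\alpha=ne_0$. The coefficients of $\xi_j^m$ then give $n=n^m$. So each vector outside our list is resonant only on a closed nowhere dense subset of $\mathcal C$. The zeros of $\cT_{\rm in}\cT_{\rm out}$ near $\xi^*$ also form such a set, and Baire's theorem applies.
\end{proof}

This $\xi$ is fixed from now on. The next lemma, which is a form of the argument in \cite{ZS}, is needed only for the examples.

\begin{lem}\label{elastic}
Suppose that an equation of the form \eqref{eq} has conservation laws $\pa_t\varrho_n=\pa_xJ_n$, $0\le n\le5$. Assume that $\varrho_n$ and $J_n$ are phase-invariant differential polynomials, and that the quadratic part of $\varrho_n$ is $u\overline{D^nu}$. Let $\xi_1,\dots,\xi_6$ be distinct, with nonzero pairwise sums and $\sum(-1)^j\xi_j=\sum(-1)^j\xi_j^m=0$. Then $\cT(\xi_1,\dots,\xi_5)=0$.
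\end{lem}

\begin{proof}
The conservation laws are algebraic identities. They remain valid when $u$ and $\bar u$ are independent unknowns with values in $\C[a_1,\dots,a_6]/(a_1^2,\dots,a_6^2)$. Put $\vartheta_j=\xi_jx-\xi_j^mt$, and solve the system starting from
$$
u=\sum_{j\text{ odd}}a_je^{i\vartheta_j}+\cdots,\qquad \bar u=\sum_{j\text{ even}}a_je^{-i\vartheta_j}+\cdots .
$$
The terms of degree three are bound waves. The terms of degree five are $-it\cT_je^{i\vartheta_j}\prod_{l\ne j}a_l$ in $u$, for $j$ even, and $it\cT_je^{-i\vartheta_j}\prod_{l\ne j}a_l$ in $\bar u$, for $j$ odd. Here the $\cT_j$ are constants and $\cT_6=\cT(\xi_1,\dots,\xi_5)$. The coefficient of $a_1\cdots a_6$ in $J_n$ does not depend on $x$. Hence the same coefficient in $\varrho_n$ does not depend on $t$, which means that $\sum(-1)^j\cT_j\xi_j^n=0$. This Vandermonde system forces all $\cT_j$ to vanish.
\end{proof}

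\section{Approximate solutions}

\subsection{Modulational instability}
Let $\Phi\in C_c^\infty$ be fixed. A \emph{seed} is a function $\phi=\sum_\pm e^{i(N\pm\kappa)x}f_\pm$, where the $f_\pm$ are supported in $|x|\lesssim L$ and
\begin{equation}\label{seed}
|\pa^jf_\pm|\le N^{o(1)}\ell^{-j},\qquad f_+=\Phi(x/L)+O(N^{-1/2}),\qquad f_-=O(N^{-1/2}).
\end{equation}

\begin{lem}\label{amp}
Let $\phi$ be a seed. On $[0,2t_k]$ there are a packet $v$ and a function $h$, both supported in $|x-X(t)|\lesssim L$, with the following properties.
\begin{itemize}
\item[(a)] $v$ is an approximate solution. Its envelope equals $\sqrt\lambda\,\chi(y/N^\delta)$ at $t=0$, and satisfies $|B|^2\le(1+o(1))\lambda$ and $|\pa_y^jB|\le N^{o(1)}\sqrt\lambda$.
\item[(b)] $h$ solves the linearization of \eqref{eq} at $v$, up to an error of size $\sigma^2$ in $\Sigma$. Moreover, $h(0)=\phi(\cdot-X(0))$ and $e^{-\lambda t}h(t)\in\cA(N)$.
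\item[(c)] With the origin moved to $X(t_k)$, we have $h^*:=e^{-\lambda t_k}h(t_k)=\sum_\pm e^{i(N\pm\kappa)x}f^*_\pm$, where $|\pa^jf^*_\pm|\le N^{o(1)}\ell^{-j}$. For $|x|\le L$ and a real constant $\vartheta_0$,
$$
f_+^*=\tfrac12e^{i\vartheta_0}\Phi(x/L)+O(N^{-\delta/3}).
$$
\end{itemize}
\end{lem}

\begin{proof}
Put $S=\lambda t$, so that $0\le S\lesssim\log N$, and $B=\sqrt\lambda\,b$. Let $\mathcal B$ be the class of functions of $(y,S)$ that are supported in $|y|\lesssim N^\delta$ and have all derivatives of size $N^{o(1)}$. Equation \eqref{nls} reads $ib_S=-|b|^2b+\mathcal Q(b)$, where $\mathcal Q$ and its differential map $\mathcal B$ into $N^{-\delta}\mathcal B$.

Write $\chi$ for $\chi(y/N^\delta)$, and start from $b_0=\chi e^{iS\chi^2}$. After the factor $e^{iS\chi^2}$ is removed, the linearization of $ib_S=-|b|^2b$ at $b_0$ is $if_S=-2\chi^2\operatorname{Re}f$. Its propagator is linear in $S$, so its Duhamel operator preserves $\mathcal B$. Each correction by this operator improves the residual by $N^{-\delta}$. We obtain $b\in b_0+N^{-\delta}\mathcal B$, which proves (a).

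In the equation linearized at $b$, insert $e^{iS\chi^2}(e^{i\kappa\ell y}f_++e^{-i\kappa\ell y}f_-)$. Since $\beta(\kappa\ell)^2=\lambda$, it suffices that $\mathbf f=(f_+,\bar f_-)$ solve
$$
\mathbf f_S=\begin{pmatrix}-i(1-\chi^2)&i\chi^2\\-i\chi^2&i(1-\chi^2)\end{pmatrix}\mathbf f+\mathcal Q'\mathbf f .
$$
Here $\mathcal Q'$ is a differential operator in $y$ that maps $\mathcal B$ into $N^{-\delta/2}\mathcal B$. The Hermitian part of the matrix has norm at most $1$. So the $j$th $y$-derivative of its exponential at time $S$ is $O((1+S)^je^S)$, and its Duhamel operator preserves $e^S\mathcal B$. Iteration gives $\mathbf f\in e^S\mathcal B$ with as small a residual as required. Where $\chi=1$, the first iterate is $f_+(0)\cosh S+i\bar f_-(0)\sinh S$. This proves (b) and (c).
\end{proof}

We record that
\begin{equation}\label{mass}
\|v\|_{L^\infty}^2L\lesssim\lambda N^\delta\eta\le N^{-2/3}.
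\end{equation}

\subsection{Geometric optics}
The transfer between two levels takes place on $[t_k,t_k^+]$, where $t_k^+=t_k+2N^{41}K^{1-m}$. We parametrize this interval by $t=t_k+K^{1-m}(\tau+N^{41})$, $|\tau|\le N^{41}$. We look for a formal solution
\begin{equation}\label{ansatz}
\sum_{\alpha\in\Z^4}e^{iK(\xi_\alpha x-\Omega_\alpha\tau)}U_\alpha(x,\tau),\qquad
U_\alpha=\sum_{p\ge|\alpha|,\ n\ge0}a^p\varepsilon^nU_\alpha^{p,n},\qquad U_0^{0,0}=w(x).
\end{equation}
The equation for the mode $\alpha$ is
$$
\bigl(\Omega_\alpha+i\varepsilon\pa_\tau-(\xi_\alpha+\varepsilon D)^m\bigr)U_\alpha=\varepsilon[\cN_3]_\alpha+\varepsilon^2[\cN_5]_\alpha ,
$$
where on the right $D$ acts on each $U_{\alpha'}$ as $\xi_{\alpha'}+\varepsilon D$.

This is a recursion in $p+n$. If $\alpha$ is not resonant, then $U_\alpha^{p,n}$ is a differential polynomial in the coefficients with $p'\le p$ and $n'<n$. If $\alpha$ is resonant, then
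\begin{equation}\label{transport}
i(\pa_\tau+c_\alpha\pa_x)U_\alpha^{p,n}=2\mathfrak c(\xi_\alpha,0,0)|w|^2U_\alpha^{p,n}+\mathfrak c(0,-\xi_\alpha,0)w^2\overline{U_{-\alpha}^{p,n}}+S_\alpha^{p,n}.
\end{equation}
The source $S^{p,n}_\alpha$ is a differential polynomial in coefficients of smaller total order. For $\alpha=0$ the velocity and the two potential terms vanish. For $\alpha\ne0$, \eqref{transport} is a linear system of ordinary differential equations along rays, whose propagator is bounded by $\exp(C\|w\|_{L^2}^2)$.

We denote by $\dot U$ a solution of the linearized recursion. Statements about $U_\alpha$ and $\dot U_\alpha$ refer to each of their coefficients, as functions of $(x,\tau)$.

Choose real numbers $\zeta_j=O(N)$ with $\sum_{j=1}^4(-1)^j\zeta_j(x-c_j\tau)=(N+\kappa)x$. This is possible because $c_1\ne c_2$. Put $H_j=e^{i\zeta_j(x-c_j\tau)}\chi((x-c_j\tau)/L)$. Then
\begin{equation}\label{product}
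H_1\bar H_2H_3\bar H_4=e^{-i(N+\kappa)x}\,\Xi(x/L,\tau/L),\qquad \Xi(x,\tau)=\prod_{j=1}^4\chi(x-c_j\tau).
\end{equation}

Our solutions live near finitely many lines in the $(x,\tau)$-plane. A line $\Gamma$ is either \emph{static}, of type $e_\Gamma=0$, or has velocity $c_j$ and type $e_\Gamma=e_j$ for some $0\le j\le4$. We write $Z_\Gamma$ for the derivative along $\Gamma$. The intersection points are \emph{vertices}. Removing $O(L)$-neighborhoods of the vertices from $O(L)$-neighborhoods of the lines leaves the \emph{edges}. The resonant coefficients are prescribed at $\tau=-N^{41}$, and are zero unless stated otherwise. We need two configurations.

\emph{The model configuration} has six lines through the origin. They are a static line, the messenger line of type $e_0$, and four \emph{reading lines} of types $e_1,\dots,e_4$. We take for $w$ the function $v(0)$, translated so that its center is $0$. The other data are
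$$
U_{e_j}^{1,0}=H_j\quad(1\le j\le4),\qquad \dot U_{e_0}^{4,1}=\chi\bigl((x-c_0\tau)/(C_*L)\bigr),
$$
where $C_*$ is a large constant.

\emph{The full configuration} is defined for $k\ge2$. We put the origin $Q_{\rm in}$ at the center $X(t_k)$ of $v(t_k)$, and keep the six lines through it. We add a right static line through the center $X_{k-1}(0)$ of $v_{k-1}(0)$. It meets the messenger line at a point $Q_{\rm out}$. We also add four \emph{writing lines} of types $e_1,\dots,e_4$ through $Q_{\rm out}$. The data are
$$
w=v(t_k)+\rho,\qquad U_{e_j}^{1,0}=\gamma_jH_j+\gamma_j'H_j',\qquad \dot U_0^{0,0}=h^* .
$$
Here $H_j'$ is the function $H_j$ of level $k-1$, centered at $Q_{\rm out}$. The constants $\gamma_j,\gamma_j'$ have modulus $\sim1$. The function $\rho$ is supported within $O(R)$ of the right static line, and $\|\pa^j\rho\|_{L^2}\le C_jR^j$. There is one exception to our convention on the data: \emph{on the right static line, the coefficients $U_0^{p,n}$ with $p+n>0$ are required to vanish at the final time $\tau=N^{41}$.}

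The vertices lie in $|\tau|\lesssim N^{40}$, at mutual distances $\gtrsim N^{40}$. Every vertex other than $Q_{\rm in}$ and $Q_{\rm out}$ lies on exactly two lines, and neither is the messenger line.

\begin{lem}\label{support}
In both configurations, $U$ and $\dot U$ belong to $\cA(N)$ and are supported within $O(L)$ of the lines. Near a vertex, only integer combinations of the types of the lines through it occur. On an edge of $\Gamma$, only odd multiples of $e_\Gamma$ occur, and only $e_\Gamma$ itself if $m=2$. On such an edge each coefficient is annihilated by a power of $Z_\Gamma$.
\end{lem}

\begin{proof}
We argue by induction on $p+n$, and add the claim that $\sum\alpha_j$ is odd near vertices that are not on a static line. The support properties are preserved by products of odd degree. They therefore hold for the sources and for the non-resonant modes. By Lemma \ref{generic}, a resonant mode that is forced near a vertex equals $\pm e_\Gamma$ for a line $\Gamma$ through that vertex. So \eqref{transport} carries it along $\Gamma$. If $m=2$, the only resonant mode on an edge is $e_\Gamma$, and by phase invariance it forces no other mode.

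On an edge the potential terms vanish. Hence each coefficient is a polynomial along the rays, of degree bounded in terms of $p+n$. Finally, the $j$th derivatives of $|w|^2$ and $w^2$ are $O(N^j)$ in $L^1$. Differentiating \eqref{transport} gives the bounds in $\cA(N)$.
\end{proof}

Multiply $f^*_\pm$ by $e^{\pm i\vartheta}$ in the full configuration, or the datum $\dot U_{e_0}^{4,1}$ by $e^{i\vartheta}$ in the model. By real linearity, $\dot U$ becomes $e^{i\vartheta}\dot U^++e^{-i\vartheta}\dot U^-$. This defines $\dot U^\pm$. The next lemma says that the messenger is the only wave that carries the signal.

\begin{lem}\label{selection}
In the full configuration, the following hold on the edges to the left of the right static line:
\begin{itemize}
\item[(i)] on the static line, $e^{-iNx}U_0$ and $e^{-i(N\pm\kappa)x}\dot U_0^\pm$ are slow;
\item[(ii)] on the reading lines, $e^{-i\zeta_j(x-c_j\tau)}U_{e_j}$ is slow;
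\item[(iii)] on the messenger line, $\dot U^+_{e_0}$ is slow;
\item[(iv)] on the writing lines, $U_{e_j}\in\cA(R)$.
\end{itemize}
All other modes of $U$ and $\dot U^\pm$ are negligible on these edges. On the right static line, $U_0\in\cA(R)$, and $\dot U_0$ is negligible before $Q_{\rm out}$. Near $Q_{\rm out}$, both $U$ and $\dot U$ belong to $\cA(R)$.

In the model configuration, {\rm(i)--(iii)} hold on all edges, and the other modes are negligible there.
\end{lem}

\begin{proof}
Let $Y$ and $Z$ be constant vector fields. Call $f$ \emph{$Y$-slow} if $|Y^j\pa^lf|\le C_{j,l}N^{C+l}\ell^{-j}$ for all $j,l$. We use three observations.

(1) Let $\phi$ be real and linear, with $|\nabla\phi|\lesssim N$ and $|Z\phi|\gtrsim\kappa$. If $f$ is $Z$-slow and $Z^n(e^{i\phi}f)=0$, then $f$ is negligible. Indeed, $f$ is a fixed linear combination of the functions $(Z\phi)^{-j}Z^jf$ with $1\le j\le n$. Each use of this identity gains a factor $(\kappa\ell)^{-1}\le N^{-\delta/2}$.

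(2) If $f$ is $Y$-slow, $Z^nf=0$, and $Y,Z$ are independent, then $f$ is slow. To see this, write $\pa_x$ and $\pa_\tau$ in terms of $Y$ and $Z$.

(3) At a vertex to the left of the right static line, or at the vertex of the model, put
$$
\phi_\alpha={\sum_j}'\alpha_j\zeta_j(x-c_j\tau)+\Bigl(1-\sum_{j=1}^4\alpha_j\Bigr)Nx .
$$
The primed sum runs over the reading lines through the vertex. Suppose that $e^{-i\phi_\alpha}U_\alpha$ and $e^{-i(\phi_\alpha\pm\kappa x)}\dot U^\pm_\alpha$ are $Y$-slow on the incoming edges. Then they are $Y$-slow near the vertex and on the outgoing edges. Indeed, $\phi_\alpha$ is affine in $\alpha$, so by phase invariance these exponentials factor out of the recursion. This adds a real constant potential to \eqref{transport}, which does not affect the bound on the propagator. The variable potentials become $|w|^2$ and $e^{-2iNx}w^2$. By Lemma \ref{amp} and \eqref{mass}, their $j$th derivatives are $O(\ell^{-j})$ in $L^1$ near the vertex. We now apply $Y^j\pa^l$ and induct on $p+n$, and then on $j+l$. The same argument propagates the property $e^{-i\phi_\alpha}U_\alpha\in\cA(R)$.

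The assertions hold on the initial edges. We pass through the vertices in order of time.

\emph{The vertex $Q_{\rm in}$, and the vertex of the model.} Observation (3) applies for every $Y$. On a reading line, $\alpha=ne_j$ and $Z_\Gamma\phi_\alpha=c_j(1-n)N$. On the messenger line, $\alpha=ne_0$ and $\phi_\alpha=((1-n)N-n\kappa)x$. By (1), only $U_{e_j}$ and $\dot U^+_{e_0}$ survive on these lines. Their phases, and those on the static line, are the ones stated.

\emph{A writing line $\Gamma$ meets the left static line.} Take $Y=Z_\Gamma$. The incoming coefficients on $\Gamma$ are $Y$-slow, because a power of $Y$ annihilates them. So (3) applies. On the outgoing edge of $\Gamma$, (1) leaves only $U_{e_j}$, which stays in $\cA(R)$. On the outgoing static edge, (2) gives (i).

\emph{A writing line $\Gamma$ meets a reading line.} Here $w=0$. By phase invariance, the modes with $\sum\alpha_j\ne1$ stay negligible, and so does $\dot U$. Observations (3) and (2), with $Y=Z_\Gamma$, give (ii). The last sentence of (3) gives (iv).

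\emph{The right static line.} All velocities are nonnegative, so the preceding steps are not affected by the data on this line. We repeat the argument of (3) in the class $\cA(R)$, for the whole line at once. We use the phase $\alpha_j\zeta_j(x-c_j\tau)$ where a reading line crosses, and no phase at $Q_{\rm out}$. The $j$th derivatives of $|\rho|^2$ and $\rho^2$ are $O(R^j)$ in $L^1$. It makes no difference that $U_0$ is integrated backward in $\tau$. Finally, all incoming parts of $\dot U$ are negligible until the messenger arrives.
\end{proof}

\subsection{The leading coefficients}
Write $U_{\pm j}=U^{1,0}_{\pm e_j}$ for $1\le j\le4$. If $m=2$, then $U_{-j}=0$. The resonant ones among these functions solve \eqref{transport} without a source. By \eqref{mass}, crossing the packet $v$ changes them by $O(N^{-2/3})$.

A coefficient $U_\alpha^{p,n}$ with $p=|\alpha|$ depends only on coefficients of the same kind. Those with $n=0$ vanish, apart from $w$ and the $U_{\pm j}$, because $e_0$ is not a sum of three of the vectors $0,\pm e_1,\dots,\pm e_4$. Those with $n=1$ and $\alpha$ non-resonant are the bound waves in \eqref{tree}. Hence
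\begin{equation}\label{read}
S_{e_0}^{4,1}=\cT_{\rm in}\,U_1\bar U_2U_3\bar U_4\,w+\cdots .
\end{equation}
The omitted terms are similar monomials. Each has one factor $w$ or $\bar w$ and one factor from each of the four waves, and at least one of these is a $U_{-j}$ or its conjugate. The source $S^{4,1}_{-e_0}$ also consists of monomials with one factor from $w$ and one from each wave.

Next consider $Q_{\rm out}$ or the vertex of the model, and work modulo negligible functions. The only incoming part of $\dot U$ is $\dot U_{e_0}$, and $\dot U_{e_0}^{4,0}=0$. By induction, $\dot U_\alpha^{p,n}=0$ unless $p\ge4+\min_\pm|\alpha\mp e_0|$. In particular, $\dot U_0$ starts at $p=8$.

The coefficients for which equality holds depend only on one another and on the $U^{|\alpha|,n}_\alpha$. They all vanish for $n=0$. For $n=1$ only $\dot U^{4,1}_{\pm e_0}$ survive, because the other resonant vectors have distance at least $3$ from $\pm e_0$. If $\nu=1$, the equation for the zero mode has an additional overall factor $\varepsilon D$. We conclude that
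\begin{equation}\label{lead}
\dot U_0^{8,n}=0\quad(n<2+\nu),\qquad \dot U_0^{8,2+\nu}=D^\nu F,
\end{equation}
where $F$ vanishes before the vertex and
\begin{equation}\label{write}
i\pa_\tau F=\cT_{\rm out}\,\dot U_{e_0}^{4,1}\,\bar U_1U_2\bar U_3U_4+\cdots .
\end{equation}
Up to constants and conjugations, the omitted terms are of two kinds:
\begin{itemize}
\item similar quintic monomials that contain $\dot U^{4,1}_{-e_0}$ or some $U_{-j}$;
\item the cubic monomials $w\,\dot U^{4,1}_{\pm e_0}U^{4,1}_{\pm e_0}$ and $w\,\dot U^{7,2}_{\pm e_j}U_{\pm j}$.
\end{itemize}
The source of $\dot U^{7,2}_{\pm e_j}$ is a sum of products of $w$, $\dot U_{\pm e_0}^{4,1}$, and three of the four waves. Thus
\begin{equation}\label{system}
U_{\pm j},\qquad \dot U_{\pm e_0}^{4,1},\qquad U^{4,1}_{\pm e_0},\qquad \dot U^{7,2}_{\pm e_j},\qquad F
\end{equation}
solve a closed triangular system of transport equations, with no derivatives in the sources.

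\begin{lem}\label{seedlem}
Let $F_k$ be the value of $F$ after the vertex in the model configuration of level $k$. Then $\phi_k=L^{-1}N^{-\nu}D^\nu F_k$ is a seed, with $\Phi(x)=-i\cT_{\rm out}\int\Xi(x,\tau)\,d\tau$. The function $F_k$ does not change if the incoming $\dot U_{e_0}^{4,1}$ is replaced by the constant $1$.
\end{lem}

\begin{proof}
In the sources for \eqref{system}, the messenger always multiplies a function supported in $|x-c_0\tau|\lesssim L$. This gives the last assertion when $C_*$ is large.

The right side of \eqref{write} is supported within $O(L)$ of the origin. The functions $U^{4,1}_{\pm e_0}$ and $\dot U^{7,2}_{\pm e_j}$ are $O(\|w\|_{L^\infty}L)$. By \eqref{mass}, the omitted terms in \eqref{write} are $O(N^{-2/3})$. Hence \eqref{product} gives
$$
L^{-1}F_k=e^{i(N+\kappa)x}\Phi(x/L)+O(N^{-2/3}).
$$
Multiplying the messenger by $e^{i\vartheta}$ multiplies the main term by $e^{i\vartheta}$. So this term belongs to $F_k^+$, and $F_k^-=O(LN^{-2/3})$. By observation (3) in the proof of Lemma \ref{selection}, applied to the right side of \eqref{write}, the functions $e^{-i(N\pm\kappa)x}F_k^\pm$ are slow. Now \eqref{seed} follows from \eqref{interp}.
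\end{proof}

The model uses only $v(0)$, which is explicit. We can therefore define $v_k$ and $h_k$ by applying Lemma \ref{amp} to the seed $\phi_k$.

\begin{lem}\label{messenger}
In the full configuration, take $\gamma_2=\gamma_3=\gamma_4=1$. On the edge from $Q_{\rm in}$ to $Q_{\rm out}$,
$$
\dot U^{4,1}_{e_0}=L\bigl(\gamma_1\mathfrak m+O(N^{-\delta/4})\bigr)\qquad\text{for }|x-c_0\tau|\le R^2 .
$$
Here $\mathfrak m$ is a constant whose modulus is positive and independent of $k$. Moreover, $\|h^*\|_{L^\infty}\gtrsim1$.
\end{lem}

\begin{proof}
We linearize \eqref{transport} and \eqref{read} in $w$. Near $Q_{\rm in}$ we have $\dot U_{\pm j}=O(\|w\|_{L^\infty}LN^{o(1)})$ and $U^{4,1}_{\pm e_0}=O(\|w\|_{L^\infty}L)$. By \eqref{mass}, the outgoing value of $\dot U_{e_0}^{4,1}$ on a ray is
$$
-i\gamma_1\cT_{\rm in}\int e^{-i(N+\kappa)x}h^*(x)\,\Xi(x/L,\tau/L)\,d\tau+O(LN^{-1/2}),
$$
with the integral taken along the ray. Since $c_4\ge4c_0$ and $R^2\le LN^{-\delta/2}$, the integrand is supported in $|x|\le L$. The contribution of $f_-^*$ contains $e^{-2i\kappa x}$, and it is $O(LN^{-\delta/3})$ after one integration by parts. By Lemma \ref{amp}(c), the first claim holds with
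$$
\mathfrak m=-\frac i2e^{i\vartheta_0}\cT_{\rm in}\int\Phi(c_0\tau)\,\Xi(c_0\tau,\tau)\,d\tau .
$$
This is nonzero, because $\Xi\ge0$, $\Xi(0,0)=1$ and $\cT_{\rm in}\cT_{\rm out}\ne0$. The same integral gives the lower bound on $h^*$.
\end{proof}

\subsection{The construction at one level}
For $k=1$ there is no transfer, and we put $t_1^+=t_1$.

\begin{prop}\label{level}
For $k\ge1$ and $0\le\theta\le1$ there are functions $\rho_k(x)$ and $V_k^\theta(x,t)$, $0\le t\le t_k^+$, with $\rho_1=\varphi$. They are supported in $|x|\le R$ and in $|x|\lesssim K^2$, respectively. The function $V_k^\theta$ is smooth in $x$, and continuous and piecewise smooth in $t$. Moreover:
\begin{itemize}
\item[(a)] $\|\pa^j\rho_k\|_{L^2}\le C_jR^j$ and $\|\rho_{k+1}-\rho_k-v_k(0)\|_\Sigma\lesssim N^{-\delta/2}$.
\item[(b)] $|\pa^l(V_k^\theta-\rho_k-v_k)|\le N^{-\delta/2}\jx^{-5}$ for $l\le18$. For $t\le t_k$, we have $V_k^\theta=V_k^0+\theta\sigma h_k$ and $|\pa^jV_k^0|\le C_jK^{j+1}$.
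\item[(c)] $\|\Res(V_k^\theta)(t)\|_\Sigma\le K^{-980}e^{\lambda(t-t_k)}$.
\item[(d)] If $k\ge2$, then
\begin{equation}\label{match}
\bigl\|V_k^\theta(t_k^+)-V_{k-1}^\theta(t_k^+)-v_k^+-\omega_k(t_k^+)\bigr\|_\Sigma\le\sigma_{k-1}K_{k-1}^{-500}.
\end{equation}
Here the envelope $B$ of $v_k^+$ at time $t_k^+$ is supported in $|y|\lesssim N^\delta$, and $\|\pa_y^jB\|_{L^2}\le N^{(j+1)\delta+o(1)}$. The function $\omega_k$ is defined on $[t_k^+,1]$ and supported in $N^{40}\le x\lesssim K^2$. It satisfies $\|\Res(\omega_k)\|_\Sigma\lesssim\sigma^2$ and $|\pa^l\omega_k|\le K^{-1}\jx^{-5}$ for $l\le18$. Both $v_k^+$ and $\omega_k$ depend on $\theta$.
\end{itemize}
\end{prop}

\begin{proof}
For $k=1$, let $V_1^\theta$ be the sum of $v_1+\theta\sigma h_1$ and the evolution of $\varphi$ given by Lemma \ref{short}. Let $k\ge2$, and suppose that level $k-1$ has been constructed.

\emph{Step 1: the background.} Let $\rho=\rho_k$ be the convolution of $V_{k-1}^0(t_k^+)$ with a compactly supported mollifier of width $1/R$. Since $R=K_{k-1}^3$, a fixed large number of vanishing moments ensures that
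\begin{equation}\label{moll}
\|\rho-V_{k-1}^0(t_k^+)\|_\Sigma\le\sigma_{k-1}^2 .
\end{equation}
On $[0,t_k^+]$, the function $V_{k-1}^0$ changes by $O(t_kR^C)$ in $L^\infty$, and $v_{k-1}$, $h_{k-1}$ change by $O(t_kR^C)$ in $\Sigma$. With (b) at level $k-1$, this gives the second estimate in (a) at that level. By \eqref{size} it follows that $\|\rho\|_{L^2}$ and $\|V_{k-1}^0(t_k^+)\|_{L^2}$ are at most $\|\varphi\|_{L^2}+1$. This proves the first estimate in (a), with constants independent of $k$. The constants in the expansions of level $k$ depend on the previous levels only through this estimate.

\emph{Step 2: the transfer.} Take the full configuration with this $\rho$. The constants $\gamma_1$ and $\gamma_j'$ are chosen in Step 4. On $[t_k,t_k^+]$ put
$$
V_k^\theta=\sum_{p+n\le2000}\ \sum_\alpha a^p\varepsilon^ne^{iK(\xi_\alpha x-\Omega_\alpha\tau)}\bigl(U_\alpha^{p,n}+\theta z\dot U_\alpha^{p,n}\bigr).
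$$
Each term of the residual has order $p+n>2000$, or is at least quadratic in $z$. By Lemma \ref{support}, the residual is $O(N^CK^{19}(\varepsilon^{2000}+z^2))$ in $\Sigma$. This proves (c) on this interval. The estimate in (b) holds because every nonzero mode has a factor $a$, and every correction to $w$ in the zero mode has a factor $\varepsilon$, $a$ or $z$.

\emph{Step 3: the interval $[0,t_k]$.} At $t=t_k$, the function $V_k^\theta$ is a sum of three parts with disjoint supports.

The first part consists of four waves of frequencies $K\xi_j$, located at $x=-c_jN^{41}+O(N^{40})$. We continue each backward by Lemma \ref{free}(a). They move to the left and remain disjoint.

The second part is $v_k(t_k)+\theta zh^*$. We continue it as $v_k+\theta\sigma h_k$.

The third part lies on the right static line. It is independent of $\theta$, and it belongs to $\rho+\varepsilon\cA(R)$ by Lemma \ref{selection}. We continue it backward by Lemma \ref{short}, with $\varrho=R$ for $|x|\le R$ and $\varrho=\varepsilon N^C$ elsewhere.

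These lemmas and \eqref{order} give (b). The residual is $O(N^C\sigma^2e^{2\lambda t})=O(N^Cz^2e^{2\lambda(t-t_k)})$, which gives (c).

\emph{Step 4: the new seed.} We compare the system \eqref{system} near $Q_{\rm out}$ with the model of level $k-1$. First consider it with the background $V_{k-1}^0(0)$ in place of $\rho$. In this step, ``negligible'' and the class $\cA$ refer to level $k-1$ until we say otherwise.

By Step 3, the part of this background to the left of $v_{k-1}(0)$ consists of four disjoint pieces $e^{iK_{k-1}\xi_ix}g_i$, with $\|\pa^jg_i\|_{L^2}\le C_jK_{k-1}^{-30}N_{k-1}^j$. (There are no such pieces if $k=2$.) The sourceless equation \eqref{transport} is an ordinary differential equation in $x$, and it is the same on all parallel rays. Suppose that a wave of type $e_j$ enters one of these pieces. If $m=3$, it creates a component of type $-e_j$. As in observation (3), this component lies in $e^{2iK_{k-1}\xi_ix}\cA(N_{k-1})$. It is constant beyond the piece, so it is negligible there, as in observation (1). Thus, up to negligible errors, crossing the four pieces multiplies a wave of type $e_j$ by a constant $\varsigma_j=1+o(1)$, for $0\le j\le4$. We choose
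$$
\gamma_j'=\varsigma_j^{-1},\qquad \gamma_1=(\mathfrak m\varsigma_0)^{-1}.
$$

With the incoming data $U_j=\gamma_j'H_j'$ and $\dot U_{e_0}^{4,1}=\varsigma_0^{-1}$, the waves therefore reach $v_{k-1}(0)$ with the data of the model. To the right of this packet, only the cubic terms of \eqref{write} remain. They contain $U^{4,1}_{\pm e_0}$ or $\dot U^{7,2}_{\pm e_j}$, which are negligible by the last assertion of Lemma \ref{selection}. So the final value of $F$ for this problem is $F_{k-1}$, up to a negligible error.

We return to level $k$ and the true problem. On a region of diameter $O(R)$, the solution of the triangular system \eqref{system} depends on $w$ and on bounded incoming data with Lipschitz constant $R^C$ in $L^\infty$. We divide $\dot U$ and $F$ by $L$. By Step 1, \eqref{mass}, and Lemmas \ref{selection} and \ref{messenger}, the true background and data then differ from those above by $O(N^{-\delta/4})$. Hence the final value of $F$ satisfies
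$$
|L^{-1}F-F_{k-1}|\le R^{-1000},
$$
where $F_{k-1}$ is centered at $X_{k-1}(0)$. Both functions lie in $\cA(R)$ and are supported in $|x|\lesssim R$. By \eqref{interp},
\begin{equation}\label{newseed}
\bigl\|(L\,L_{k-1}N_{k-1}^\nu)^{-1}D^\nu F-h_{k-1}(0)\bigr\|_\Sigma\le R^{-900}.
\end{equation}

\emph{Step 5: the time $t_k^+$.} Since $c_0$ is the smallest velocity, the right static line has no vertex after $Q_{\rm out}$. On this line $U_0=\rho$ at the final time. The terms of $z\dot U_0$ that come after those in \eqref{lead} are $O(za^8\varepsilon^{3+\nu}N^C)$. By \eqref{newseed} and the definition of $\sigma_{k-1}$, the part of $V_k^\theta(t_k^+)$ on this line equals
$$
\rho+\theta\sigma_{k-1}h_{k-1}(0)+O(\sigma_{k-1}R^{-900})\qquad\text{in }\Sigma .
$$
By Step 1, this differs from $V_{k-1}^\theta(t_k^+)$ by at most $\sigma_{k-1}K_{k-1}^{-500}$.

Let $v_k^+$ be the part on the left static line. Its bounds follow from Lemma \ref{amp}(a) and Lemma \ref{selection}(i). What remains consists of five groups of waves of size $O(aN^C)$, located at $x=c_jN^{41}+O(N^{40})$. If $m=2$, each group has a single frequency, and we continue it forward by Lemma \ref{free}(a). If $m=3$, we continue all of them together by Lemma \ref{free}(b). This defines $\omega_k$ and proves (d).
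\end{proof}

\section{A priori estimates}

\subsection{Packets after the transfer}
After the time $t_k^+$ we follow the packet of level $k$ by means of the exact solution. Let $M=N^{1/100}$. Let $P$ be convolution in $y$ with $M\chi(My)/\int\chi$, and let $P_*=\chi(D/N^{1/10})$. For a packet $v$ with envelope $B$, let $\Pi_v$ be the operator that acts on envelopes by
$$
g\longmapsto-B^2\,\overline{Pg}.
$$
This is the part of the linearization of \eqref{nls} that causes the instability.

Let $u$ be a Schwartz solution of \eqref{eq} on a subinterval of $[t_k^+,1]$ that starts at $t_k^+$, and let $u^\sharp$ be its envelope. Define $B$ by
\begin{equation}\label{follow}
iB_t=\beta D^2B-|B|^2B+\eta\,\mathcal E(P_*B)-\tilde B^2\,\overline{P(u^\sharp-\tilde B)},\qquad \tilde B=\chi(y/N^{1/10})B,
\end{equation}
with the envelope of $v_k^+$ as initial value. This equation loses no derivatives. It is locally well-posed in $H^1$ and preserves the Schwartz class. Let $\tilde v_k$ be the function with envelope $\tilde B$.

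\begin{lem}\label{used}
As long as $|u-\tilde v_k|\le N^{-120}$ on $|y|\le3N^{1/10}$, the solution of \eqref{follow} continues to exist, $\tilde v_k$ is a packet, and
$$
\bigl\|\Res(\tilde v_k)-\Pi_{\tilde v_k}(u-\tilde v_k)\bigr\|_\Sigma\le\sigma^2 .
$$
\end{lem}

\begin{proof}
For each $j\ge1$, the cubic NLS conserves a functional of the form $\|B\|_{L^2}^2+\|\pa^jB\|_{L^2}^2$ plus multilinear terms of degree at least four that are bounded on $H^j$; see \cite{ZSh}. On a small ball of $H^j$ this functional is comparable to $\|B\|^2_{H^j}$, and its differential has norm $O(\|B\|_{H^j})$. We apply it to $\Lambda^{-1}B(y/\Lambda)$. Put $\|B\|_{j,\Lambda}=\|B\|_{L^2}+\Lambda^{-j}\|\pa^jB\|_{L^2}$, and let $f$ be the sum of the last two terms in \eqref{follow}. As long as $\|B\|^2_{j,\Lambda}\le c(j)\Lambda$, we obtain
$$
\|B(t)\|_{j,\Lambda}\lesssim\|B(t_k^+)\|_{j,\Lambda}+\int_{t_k^+}^t\|f\|_{j,\Lambda}\,dt' .
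$$
We use this with $\Lambda=N^{3\delta}$ and $j=25$, and with $\Lambda=M$ and any fixed $j$. Initially $\|B\|_{j,\Lambda}\le N^{\delta+o(1)}$. While $\|B\|_{j,\Lambda}\le N^{5\delta/4}$, the product estimate gives
$$
\|f\|_{j,\Lambda}\lesssim\bigl(\eta N^{3/10}+N^{-119}(M/\Lambda)^j\bigr)\Lambda^2N^{5\delta}\|B\|_{j,\Lambda}\le N^{-1/2}\|B\|_{j,\Lambda}.
$$
By continuity, $\|B\|_{j,\Lambda}\le N^{\delta+o(1)}$ throughout. The first choice of $\Lambda$, together with \eqref{follow}, shows that $\tilde v_k$ is a packet.

Next let $\mathsf w=\langle y/M\rangle$. The cubic term does not contribute to the weighted mass, so
$$
\frac d{dt}\|\mathsf w^jB\|_{L^2}\lesssim M^{-1}\|\mathsf w^{j-1}B_y\|_{L^2}+\|\mathsf w^jf\|_{L^2}\lesssim\|\mathsf w^jB\|_{L^2}+\|B\|_{j,M}.
$$
Here we used interpolation and the boundedness of $P_*$ on weighted spaces. Thus $\|\mathsf w^jB\|_{L^2}+\|B\|_{j,M}\le N^{2\delta}$ for each $j$. Since $M=N^{1/100}$, both $B-P_*B$ and $B-\tilde B$ are negligible. Comparing \eqref{follow} with \eqref{nls} gives the estimate for the residual.
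\end{proof}

\subsection{The energy estimate}
In the next estimate the growth rate must be $(1+o(1))\lambda_k$, and no constant may depend on the number of packets.

\begin{prop}\label{energy}
Let $V=\rho_k+\sum_{j=k}^nv_j+\omega$ on an interval $[t',t'']\subset[0,1]$. Suppose that $v_j$ is a packet of level $j$, that $|\pa^l\omega|\le\jx^{-4}$ for $l\le18$, and that the envelope of $v_k$ satisfies $|B|^2\le(1+o(1))\lambda_k$. Let $r$ be a Schwartz solution of
$$
ir_t=D^mr+\cN(V+r)-\cN(V)-\sum_{j>k}\Pi_{v_j}r+\mathcal F,\qquad \|r\|_\Sigma\le1 .
$$
Then, with $\tilde\lambda=(1+o(1))\lambda_k$ and uniformly in $n$,
$$
\|r(t)\|_\Sigma\lesssim e^{\tilde\lambda(t-t')}\|r(t')\|_\Sigma+\int_{t'}^te^{\tilde\lambda(t-\tilde t)}\|\mathcal F(\tilde t)\|_\Sigma\,d\tilde t .
$$
\end{prop}

\begin{proof}
Put $r_i=\jx^{(16-i)/4}\pa^ir$ and $R=R_k$. Let $y_j$ be the variable $y$ of level $j$, and define
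$$
\mathfrak e=|\rho_k|^2+\jx^{-3/2}+\sum_{j=k}^nN_j^{-2}\chi\bigl(y_j/(3N_j^{1/10})\bigr),\qquad
\mathcal D^2=(m-2)\sum_{i=0}^{16}\int\mathfrak e\,|\pa_xr_i|^2dx .
$$

\emph{Step 1: the equation for $r_i$.} We claim that
\begin{equation}\label{ri}
i\pa_tr_i=D^mr_i+\mathsf pD^{m-1}r_i+\mathsf q\overline{D^{m-1}r_i}+\sum_{j=k}^n\mathcal L_jr_i+\Pi_{v_k}r_i+f,
\end{equation}
where $\|f\|_{L^2}\lesssim R^C(\|r\|_\Sigma+\mathcal D)+\|\mathcal F\|_\Sigma$. The coefficient $\mathsf p$ is real, and
$$
|\mathsf p|+|\mathsf q|\le C_0\mathfrak e,\qquad |\mathsf p|+|\mathsf q|+|\mathsf p_x|+|\mathsf q_x|\lesssim R^C\jx^{-3}.
$$
In the variables of level $j$, with $B$ the envelope of $v_j$, the operator $\mathcal L_j$ is
$$
\mathcal Lg=\mathsf p_0|B|^2g+\mathsf q_0B^2\overline{(1-P)g}+\sum_{l=1}^{m-1}\eta^l\bigl(\mathsf p_l|B|^2D^lg+\mathsf q_lB^2\overline{D^lg}\bigr).
$$
The real constants $\mathsf p_l$ and $\mathsf q_l$ depend only on $i$ and the equation.

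The commutator of $D^m$ with the weight is $O(\sum_l(|r_l|+(m-2)\jx^{-3/4}|\pa r_l|))$, so it belongs to $f$.

Each monomial of $\cN(V+r)-\cN(V)-\sum_j\cN'(v_j)r$ contains $r$ and a second factor taken from $\rho_k$, $\omega$ or $r$. Apply $\pa^i$, and let $l$ be the largest number of derivatives on a factor $r$. Any other factor $r$ has at most nine derivatives. By \eqref{sob} and the bound $|\pa^{l'}v_j|\le\jx^{l'/4}$, the product of the remaining factors is $O(R^C\jx^{(i-l-13)/4})$. So the terms with $l\le i+m-2$ belong to $f$. The terms with $l=i+m-1$ give $\mathsf p$ and $\mathsf q$. These are real multiples of $|V+r|^2-\sum|v_j|^2$ and $(V+r)^2-\sum v_j^2$, and they satisfy the stated bounds.

It remains to treat $\cN'(v_j)r$ and $\Pi_{v_j}r$. On the support of $v_j$ we have $\jx^{1/4}\sim N^{10}$, with $N=N_j$. A derivative that falls on a coefficient costs at most $CN$, apart from an overall factor $N^{C\delta}$. So the terms with fewer than $i$ derivatives on $r$ gain $N^{-8}$ and belong to $f$. The same is true of the commutators with the weight. In the other terms we pass to envelopes, so that $D$ becomes $N(1+\eta D)$. The quintic terms, and the terms with a derivative on $B$, gain a factor $\eta N^{C\delta}$ and have order at most $m-2$ in $\eta D$. They belong to $f$ as well.

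What is left of $\cN'(v_j)$ is $\mathcal Lg+\mathsf q_0B^2\overline{Pg}$. If $i=0$, then $\mathsf q_0=\mu=-1$, and the last term is exactly $\Pi_{v_j}r_0$. If $i\ge1$, we move one derivative from $r$ to the kernel of $P$. This bounds $B^2\overline{Pg}$ by $N^{-8}$ times the local $L^2$ norm of $r_{i-1}$, so its coefficient does not matter. The packets have disjoint supports, so these local errors add up in $L^2$. This proves \eqref{ri}.

\emph{Step 2: the weight.} Put $W=1$ if $m=2$, and $W=\exp(-C_1\int_{-\infty}^x\mathfrak e\,dx')$ if $m=3$, with $C_1$ large compared with $C_0$. Then $W\sim1$, $|W_t|\lesssim1$ and $|W_{xxx}|\lesssim R^C$. If $m=3$, the linear flow contributes
$$
3\int W_x|\pa r_i|^2dx-\int W_{xxx}|r_i|^2dx
$$
to the derivative of $\int W|r_i|^2dx$. After one integration by parts, the first term absorbs the contributions of $\mathsf p$ and $\mathsf q$. If $m=2$, these contributions are $O(R^C\|r_i\|_{L^2}^2)$ after integration by parts, because $\mathsf p$ is real.

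The weight $W$ is constant on $|y_k|\le3N_k^{1/10}$ up to a factor $1+o(1)$, and $P$ has norm $1$. So $\Pi_{v_k}$ contributes at most $(2+o(1))\lambda_k\int W|r_i|^2dx$. Note also that $R^C=o(\lambda_k)$. With $E_0=\sum_i\int W|r_i|^2dx$, all terms of \eqref{ri} other than the $\mathcal L_j$ therefore contribute to $E_0'$ at most
\begin{equation}\label{plain}
(2+o(1))\lambda_kE_0-c\,\mathcal D^2+CE_0^{1/2}\|\mathcal F\|_\Sigma .
\end{equation}

\emph{Step 3: the correction.} Fix $i$ and $j$, and use the variables of level $j$. Put $g=\ell^{1/2}e^{-i\psi}r_i$ and
$$
\|g\|_*^2=\int_{|y|\le3N^{1/10}}\bigl(|g|^2+(m-2)\eta^2|Dg|^2\bigr)dy .
$$
Then $\sum_{i,j}\|g\|_*^2\lesssim E_0+\mathcal D^2$. In the variables $(y,t)$, the function $\Theta=W\bar B^2$, its first three $y$-derivatives and its $t$-derivative are $O(N^{C\delta})$. The same holds for $W|B|^2$. Let
$$
\mathcal K=\mathsf q_0(1-P)D^{-2}+\mathsf q_2\eta^2,
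$$
with $\mathsf q_2=0$ if $m=2$. This is an even Fourier multiplier whose kernel is supported in $|y|\le1$. It has norm $O(M^{-2})$ on $L^2$, and
\begin{equation}\label{gain}
\|\mathcal Kg\|_{H^1(\operatorname{supp}B)}+\|\mathcal K(\Theta g)\|_{H^1}\lesssim M^{-1}N^{C\delta}\|g\|_* .
\end{equation}

The contribution of $\mathcal L_j$ to $E_0'$ is $2\operatorname{Im}\int W(\mathcal Lg)\bar g\,dy$. The term with $\mathsf p_0$ vanishes. The terms with $\mathsf p_1$, $\mathsf p_2$ and $\mathsf q_1$ are $O(\eta N^{C\delta}\|g\|_*^2)$ after integration by parts. Hence this contribution is
$$
-2\operatorname{Im}J+o(1)\|g\|_*^2,\qquad J=\int\Theta\,g\,D^2\mathcal Kg\,dy .
$$
We cancel it by means of $I=\int\Theta\,g\,\mathcal Kg\,dy$. The linear part of the equation for $g$ is $ig_t=\beta D^2g+(m-2)\eta D^3g$. By \eqref{gain} and integration by parts, the term $\beta D^2$ contributes $-2i\beta J+O(M^{-1}N^{C\delta}\|g\|_*^2)$ to $I'$. For the term $\eta D^3$ we use the identity
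$$
g'''\tilde g+g\tilde g'''=\bigl((g\tilde g)''-3g'\tilde g'\bigr)',\qquad \tilde g=\mathcal Kg ,
$$
which shows that its contribution is $O(M^{-1}N^{C\delta}\|g\|_*^2)$. The same bound holds for the term with $\Theta_t$.

Near $v_j$, each of the terms of \eqref{ri} with $\mathcal L_j$, $\Pi_{v_k}$, $\mathsf p$ or $\mathsf q$ has the form $f_0+Df_1$, where $\|f_0\|_{L^2}+\|f_1\|_{L^2}\lesssim N^{C\delta}\|g\|_*$. By \eqref{gain}, these terms also contribute $O(M^{-1}N^{C\delta}\|g\|_*^2)$. Finally, $f$ contributes $o(1)\|g\|_*$ times its $L^2$ norm near $v_j$. Thus $\beta^{-1}\operatorname{Re}I'=2\operatorname{Im}J$, up to errors whose sum over $i$ and $j$ is absorbed by \eqref{plain}.

Put $E=E_0+\beta^{-1}\sum_{i,j}\operatorname{Re}I$. Then $E=(1+o(1))E_0\sim\|r\|_\Sigma^2$, and
$$
E'\le(2+o(1))\lambda_kE+CE^{1/2}\|\mathcal F\|_\Sigma .
$$
The proposition follows from Gronwall's inequality.
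\end{proof}

\section{Non-uniqueness}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T=t_1$. For $n\ge1$ and $0\le\theta\le1$, let $u=u_n^\theta$ be the Schwartz solution with initial value $V_n^\theta(0)$. By \eqref{size} and Proposition \ref{level}(a), the sequence $\rho_n$ converges in $H^s$ to a function $u_0$, and $\|u_0-\varphi\|_{H^s}\lesssim N_1^{-\delta/2}$. By Proposition \ref{level}(b), $u_n^\theta(0)\to u_0$ in $H^s$ for every $\theta$. Since $\varphi$ is arbitrary and $N_1$ can be taken as large as we like, these functions $u_0$ are dense.

\emph{Step 1: control of $u^\theta_n$.} Let $I_n=[0,t_n^+]$, and $I_k=[t_{k+1}^+,t_k^+]$ for $k<n$. On $I_k$ write
\begin{equation}\label{decomp}
u=V_k^\theta+\sum_{j=k+1}^n(\tilde v_j+\omega_j)+r ,
\end{equation}
where $\tilde v_j$ is defined by \eqref{follow}. We show, for $k=n,n-1,\dots,1$, that $u$ exists on $I_k$ and
\begin{equation}\label{claim}
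\|r\|_\Sigma\le2\sigma_kK_k^{-500}\ \text{ at the left endpoint of }I_k,\qquad \|r\|_\Sigma\le K_k^{-979}\ \text{ on }I_k .
\end{equation}

For $k=n$ the first bound holds because $r(0)=0$. Assume it for some $k$. As long as $\|r\|_\Sigma\le1$, the estimate \eqref{sob} gives the hypothesis of Lemma \ref{used} for every $j>k$. The terms of \eqref{decomp} other than $r$ have disjoint supports, so their residuals add. Therefore $r$ satisfies the hypotheses of Proposition \ref{energy}, with the packets $v_k,\tilde v_{k+1},\dots,\tilde v_n$ and with
$$
\|\mathcal F(t)\|_\Sigma\le K_k^{-980}e^{\lambda_k(t-t_k)}+C\sum_{j>k}\sigma_j^2\le2K_k^{-980}e^{\lambda_k(t-t_k)} .
$$
Recall that $\sigma_ke^{\lambda_kt_k}=z_k=K_k^{-500}$. Moreover, $\lambda_k(t_k^+-t_k)\le1$ and $e^{o(1)\lambda_kt_k}=N_k^{o(1)}$. We obtain
$$
\|r(t)\|_\Sigma\le N_k^{o(1)}\bigl(K_k^{-1000}+K_k^{-980}\bigr)\le K_k^{-979}.
$$
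By continuity and Lemmas \ref{local} and \ref{used}, this holds on all of $I_k$. At the time $t_k^+$ we pass to the next decomposition, and $r$ changes by the error in \eqref{match}. Since $K_k^{-979}\le\sigma_{k-1}K_{k-1}^{-500}$, the first bound in \eqref{claim} holds for $k-1$. This completes the induction.

\emph{Step 2: passage to the limit.} By \eqref{claim} and Proposition \ref{level}, at each time in $I_k$ we have
$$
u_n^\theta=\sum_{j<k}v_j(0)+v_k+\sum_{k<j\le n}\tilde v_j+\tilde r,\qquad \|\tilde r\|_\Sigma\lesssim1 .
$$
Bounded subsets of $\Sigma$ are precompact in $H^s$. The term of level $j$ stays in a compact subset of $H^s$, and its norm is at most $N_j^{-\delta}$ by \eqref{size}. So the functions $u_n^\theta(t)$ lie in one compact subset of $H^s$. They are also bounded in $H^{16}_{\rm loc}$.

The terms of $\cN(u_n^\theta)$ that contain $\tilde r$ are bounded in $H^1$, by \eqref{sob}. The other terms are bounded in $H^s$, by \eqref{size}. Thus $\cN(u_n^\theta)$ is bounded in $L^\infty_tH^s$, and $\pa_tu_n^\theta$ is bounded in $L^\infty_tH^{s-m}$. By the Arzel\`a--Ascoli theorem, for each $\theta$ a subsequence converges in $C([0,T];H^s)$ to a function $u^\theta$. By interpolation it also converges in $C([0,T];C^3_{\rm loc})$. This proves (i) and (ii).

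\emph{Step 3: separation.} At the time $t_k$ we have $V_k^\theta-V_k^{\theta'}=(\theta-\theta')z_kh^*$. The functions $\tilde v_j$ and $\omega_j$ with $j>k$ vanish on the support of $h^*$. We use Lemma \ref{messenger} and \eqref{claim}, and pass to the limit in $n$. This gives
$$
\|u^\theta(t_k)-u^{\theta'}(t_k)\|_{L^\infty(\operatorname{supp}h^*)}\ge c\,|\theta-\theta'|K_k^{-500}-CK_k^{-979}.
$$
If $\theta\ne\theta'$, the right side is positive for all large $k$, which proves (iii).

Finally, every nonempty open subset of $H^s$ contains one of our functions $u_0$. A continuous extension of the solution map to that set would force $u^0=u^1$ near $t=0$. This contradicts (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corkdv}]
Adding $\mathsf d_1|u|^4u_x+\mathsf d_2|u|^2u^2\bar u_x$ to the right side of \eqref{kdv} adds
$$
\Delta=-4\mathsf d_1(\xi_1+\xi_3+\xi_5)+6\mathsf d_2(\xi_2+\xi_4)
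$$
to $\cT$. At the points that define $\cT_{\rm in}$, this equals $-4\mathsf d_1(\xi_1+\xi_3)+6\mathsf d_2(\xi_2+\xi_4)$. By irreducibility, it vanishes on a nonempty open subset of $\mathcal C$ only if $\mathsf d_1=\mathsf d_2=0$. At the points that define $\cT_{\rm out}$, it equals $(6\mathsf d_2-4\mathsf d_1)(\xi_1+\xi_3)$. Since $\mu=\mathsf c_1+\mathsf c_2+\mathsf c_3-\mathsf c_4$, this proves (c).

For \eqref{kn} we have $\mu=3$. The Kaup--Newell flows have local conservation laws whose densities have the quadratic parts $u\overline{D^nu}$, $n\ge0$; see \cite{KN} or \cite[Section 1]{CCW}. By Lemma \ref{elastic}, the perturbed equation has $\cT=\Delta$ on the resonant set near the two points obtained from $\xi^*$. So it is inelastic if $2\mathsf d_1\ne3\mathsf d_2$. Otherwise the perturbation is $\mathsf d(|u|^4u)_x$ with $\mathsf d\ne0$. Then $\nu=1$, and $\Delta$ is $-12\mathsf d$ times the output frequency. Resonant points with nonzero output frequency accumulate at the points in question, because the velocities are distinct. Hence $\cT_{\rm out}=-12\mathsf d$. This proves (a).

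In (b) we have $\mathfrak c=(\xi_1^2+\xi_3^2)/2$, $\mathfrak d=0$ and $\mu=1$. Evaluating \eqref{tree} at $\xi^*=(7,5,8,9)$ gives $\cT_{\rm in}=-194/21$ and $\cT_{\rm out}=-4583/630$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdnls}]
Put $\mathsf c_*=\frac14\mathsf b(2\mathsf b-\mathsf a)$ and
$$
q=\exp\Bigl(\tfrac i2(2\mathsf b-\mathsf a)\int_{-\infty}^x|u|^2\,dx'\Bigr)u .
$$
This gauge transformation is a homeomorphism of $H^s$, and it preserves the Schwartz class. If $\mathsf c=\mathsf c_*$, a direct computation shows that it turns \eqref{dnls} into
\begin{equation}\label{standard}
iq_t+q_{xx}+i(\mathsf a-\mathsf b)(|q|^2q)_x=0 .
\end{equation}
Up to a reflection and a constant factor, this is the equation treated in \cite{HKNV}. By \cite[Theorem 1.1 and Corollary 1.2]{HKNV}, its flow on Schwartz data extends to a continuous global flow on $H^s$ for every $s\ge0$. Thus (iii) implies (ii), and (ii) clearly implies (i).

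The densities and fluxes in the conservation laws of \eqref{standard} are phase-invariant differential polynomials in $q$. They are therefore differential polynomials in $u$, with the same quadratic parts. So Lemma \ref{elastic} applies to \eqref{dnls} with $\mathsf c=\mathsf c_*$. For general $\mathsf c$, it follows from \eqref{tree} that $\cT=-12(\mathsf c-\mathsf c_*)$ at the two resonant points obtained from $\xi^*$. If $\mathsf c\ne\mathsf c_*$, the equation is inelastic, and Theorem \ref{main} excludes (i).
\end{proof}

\end{document}
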